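\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cR}{\mathcal R}
\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Conf}{Conf}

\title{Exact slopes of homological vanishing and Patterson's asymptotic over $\F_q[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
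Let $V$ be a braided vector space with involutive braiding, let $\zeta\ne\pm1$ be a root of unity, and let $\nu$ be the smaller of the orders of $\zeta$ and $-\zeta$. We prove that $H_i(B_n,V_\zeta^{\otimes n})$ vanishes with slope $1-2/\nu$, and that this is the exact slope for the braided vector space governing Gauss sums. This bounds the bias of Gauss sums of every order at primes of $\F_q[t]$ with exponent $\frac12+\frac1\nu$. When $\nu$ is a prime power and $q>2^\nu$, we obtain an asymptotic formula with a power-saving error term. This proves the function field analogue of Patterson's conjecture for these orders, with the exponent conjectured by Ma.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Since the work of Ellenberg--Venkatesh--Westerland \cite{EVW16}, the homology of braid groups has been a basic tool in arithmetic statistics over $\F_q(t)$. Many sums over squarefree polynomials are controlled by the groups $H_i(B_n,V^{\otimes n})$ of a finite-dimensional complex braided vector space $V$ \cite{ETW17,ES26}. These groups \emph{vanish with slope $s$} if they are zero for $i\le sn-C$, for some constant $C$. Up to a Betti number factor, the sum then has size at most $q^{(1-s/2)n}$.

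Ellenberg--Shusterman \cite{ES26} deduced a vanishing line from the vanishing of $H_0$. Ma \cite[Theorem 1.2]{Ma26a} showed that vanishing in an \emph{$(N,I)$ staircase}, meaning for $n\le N$ and $i\le I+n-N$, implies slope $\frac{I+1}{N+1}$, and later extended this to homological stability \cite{Ma26b}. The resulting slopes converge to the optimal one as more homology is computed, but the method does not identify the limit. In this paper we identify it for the family of braided vector spaces attached to Gauss sums. No machine computation is used.

\subsection{Main theorem}
Call $V$ \emph{symmetric} if its braiding is an involution, so that $B_n$ acts on $V^{\otimes n}$ through $S_n$. The main example is $\C_\wedge$, with basis $v_0,v_1$ and braiding $v_i\otimes v_j\mapsto(-1)^{ij}v_j\otimes v_i$. The twist $V_\zeta$ is obtained by multiplying the braiding by $\zeta$. For an integer $o\ge3$, put
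$$\nu=\begin{cases}o/2&\text{if }o\equiv2\pmod4,\\ o&\text{otherwise.}\end{cases}$$
If $\zeta$ has order $o$, then $\nu=\min(\ord(\zeta),\ord(-\zeta))\ge3$.

\begin{theorem}\label{thm:main}
Let $V$ be symmetric and let $\zeta$ be a root of unity of order $o\ge3$. There is a constant $C$, depending only on $o$ and $\dim V$, such that
$$H_i(B_n,V_\zeta^{\otimes n})=0\qquad\text{for } i<\Big(1-\frac2\nu\Big)n-C.$$
For $V=\C_\wedge$ the slope is optimal: $H_{k(\nu-2)}(B_{k\nu},V_\zeta^{\otimes k\nu})\ne0$ for all $k\ge1$. In this case we also have, for every $\epsilon>0$,
$$\dim H_{n-j}(B_n,V_\zeta^{\otimes n})\ll_{o,\epsilon}e^{\epsilon n}\,2^{\,n-\nu j/2}.$$
\end{theorem}

The slope previously known for all orders is $1-2^{\omega(o)}/o$, where $\omega(o)$ counts the primes dividing $o$ \cite[Section 6.1]{Ma26a}. It agrees with ours if $\nu$ is a prime power and is smaller otherwise. Figure \ref{fig} lists the orders for which better slopes were obtained individually in \cite[Section 7.1]{Ma26a}.

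\begin{figure}[h]
\centering
\begin{tabular}{lccccc}
\toprule
Order $o$&$12$&$15,30$&$20$&$60$&$105,210$\\
\midrule
Slope in \cite{Ma26a}&$5/6-\epsilon$&$21/25$&$17/20$&$9/10$&$33/35-\epsilon$\\
Exact slope&$5/6$&$13/15$&$9/10$&$29/30$&$103/105$\\
\bottomrule
\end{tabular}
\caption{Vanishing slopes for twists of $\C_\wedge$.}\label{fig}
\end{figure}

The proof has two steps. We first embed the homology in a twisted Hochschild homology group of the quantum shuffle algebra, and then filter by Lyndon words. The Lyndon filtration alone produces spurious families of classes, and the first step removes all those that would affect the slope.

\subsection{Application to Gauss sums and Patterson's conjecture}
Patterson \cite{Pat78} conjectured that normalized cubic Gauss sums at primes of norm at most $X$ have a bias of order $X^{5/6}/\log X$. Dunn--Radziwi\l\l\ \cite{DR24} proved a smoothed version under GRH, and an unconditional proof is announced in \cite{OAI26}. For quartic Gauss sums, the exponent $3/4$ is conjectured in \cite{DDHL}.

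Let $q$ be an odd prime power, let $\psi$ be the standard additive character of $\F_q$, and let $\chi$ be a character of $\F_q^\times$ of order $o\ge3$. Write $\xi$ for the quadratic character and $\tau(\chi)=\sum_x\chi(x)\psi(x)$. For monic $f\in\F_q[t]$, put $\Res(f,r)=\prod_{f(\alpha)=0}r(\alpha)$ and $(\frac rf)=\chi(\Res(f,r))$. Let $e(x)$ be $\psi$ of the coefficient of $t^{-1}$ in $x\in\F_q((1/t))$. We study
$$G_\chi(f)=\sum_{r\bmod f}\Big(\frac rf\Big)e\Big(\frac rf\Big),\qquad S_\chi(n)=\sum_{\deg\pi=n}\frac{G_\chi(\pi)}{q^{n/2}},$$
where $\pi$ always denotes a monic prime.

For $q\equiv1\pmod{2o}$, David--Florea--Lal\'in \cite{DFL25} bounded $S_\chi(n)$ with exponent $5/6+\epsilon$ if $o=3$, and $1-(o-2)/o^2+\epsilon$ if $o>3$. Ma \cite[Section 1.1]{Ma26a} proved
$$|S_\chi(n)|\le\frac{4^{n-1}}n\,q^{\left(\frac12+\frac{2^{\omega(o)-1}}o\right)n+C},$$
and conjectured that $|S_\chi(n)|$ grows like $q^{(1/2+1/\nu+o(1))n}$ when $\nu$ is a prime power.

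\subsubsection{Results for order $o=p^k,2p^k$}
Define
$$M_\chi(n)=\begin{cases}q^{n/2+n/o}&n\equiv0\pmod o,\\ \tau(\chi)\,q^{n/2+(n-1)/o}&n\equiv1\pmod o,\\0&\text{otherwise,}\end{cases}
\qquad \lambda_n=\xi(-1)^{\binom n2}\Big(\!-\frac{\tau(\chi)}{\tau(\chi\xi)}\Big)^{n}.$$

\begin{theorem}\label{thm:patterson}
Suppose that $\nu$ is a prime power and $q>2^\nu$. There is $\delta=\delta(q,\nu)>0$ such that
$$S_\chi(n)=\frac{M_\chi(n)-\lambda_nM_{\chi\xi}(n)}n+O_q\Big(q^{(\frac12+\frac1\nu-\delta)n}\Big).$$
\end{theorem}

If $\nu$ is odd, one of $\chi,\chi\xi$ has order $2\nu$, and its term can be absorbed in the error. For example, if $\chi$ is cubic and $q\ne7$, then $S_\chi(n)\sim q^{5n/6}/n$ along multiples of $3$. If $4\mid o$, the two terms have the same size. For $o\mid n$, the numerators in degrees $n$ and $n+1$ are then $(1-\lambda_n)M_\chi(n)$ and $(1+\lambda_n)M_\chi(n+1)$. These cannot both be small, which gives the following.

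\begin{corollary}
If $\nu$ is a prime power and $q>2^\nu$, then for all large multiples $n$ of $\nu$,
$$\max\big(|S_\chi(n)|,|S_\chi(n+1)|\big)\asymp_q\frac{q^{(\frac12+\frac1\nu)n}}n.$$
\end{corollary}

This establishes the growth rate conjectured by Ma for $q>2^\nu$. Some restriction on $n$ is necessary, since $S_\chi(n)=0$ unless $o\mid n(n-1)$.

\subsubsection{Results for general order $o$}
\begin{theorem}\label{thm:general}
For every $o\ge3$ there is a constant $C$ such that, for every $\epsilon>0$ and uniformly in $q$,
$$|S_\chi(n)|\ll_{o,\epsilon}q^{C}e^{\epsilon n}\,q^{n/2}\max\big(2,q^{1/\nu}\big)^n.$$
\end{theorem}

Thus the exponent is at most $\frac12+\frac1\nu$ as soon as $q\ge2^\nu$. When $\nu$ is not a prime power, we prove sharpness only for the homological slope, and not for the sum itself. We also do not obtain an asymptotic when $q\le2^\nu$.

Theorem \ref{thm:main} is proved in Section \ref{sec:main}. For Theorem \ref{thm:patterson} we split the sum over primes into Type I and Type II sums, in the tradition of \cite{HBP79}. Section \ref{sec:prime} supplies the homological input for the Type II sums, Section \ref{sec:typeI} evaluates the Type I sums, and Section \ref{sec:arith} combines them.

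\section{Preliminaries}
\subsection{Braided vector spaces and shuffle algebras}
For a connected graded algebra $A$ and a right module $M$, write $\Tor^A_j(M)=\Tor^A_j(M,\C)$ and $\Tor_j^A=\Tor_j^A(\C)$. A second subscript denotes the internal degree. For any braided vector space $V$, the group $H_{n-j}(B_n,V^{\otimes n})$ is dual to $\Tor_{j,n}$ of the quantum shuffle algebra of $V^*_{-1}$ \cite[Theorem 1.3]{ETW17}.

Let $X$ be a finite ordered alphabet, each letter of which is declared even or odd. A word has a \emph{content} $\gamma\in\N^X$. We write $|\gamma|$ for its length and $\bar\gamma$ for its number of odd letters. The Koszul sign rule makes $\C X$ a symmetric braided vector space, and $\C_\wedge$ is the case $X=\{0,1\}$ with $0$ even and $1$ odd. Fix $\zeta$ of order $o\ge3$ and put
$$\beta(\alpha,\gamma)=\zeta^{|\alpha||\gamma|}(-1)^{\bar\alpha\bar\gamma},\qquad\theta(\gamma)=\zeta^{|\gamma|(|\gamma|-1)}.$$
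We evaluate such functions on homogeneous elements through their contents.

The quantum shuffle algebra $\fA$ of $(\C X)_\zeta$ has the words as a basis. The product $u*v$ is the sum over all shuffles, with a factor $\beta(x,y)$ whenever a letter $y$ of $v$ is placed before a letter $x$ of $u$. It is a braided Hopf algebra \cite{Ros98}, whose coproduct $a\mapsto\sum a'\otimes a''$ is deconcatenation. The antipode is $\sS(x_1\cdots x_n)=(-1)^n\prod_{i<k}\beta(x_i,x_k)\,x_n\cdots x_1$, and it satisfies
\begin{equation}\label{eq:antipode}
\sS(ab)=\beta(a,b)\sS(b)\sS(a),\qquad\sS^2(a)=\theta(a)a.
\end{equation}
The isomorphism of \cite{ETW17} comes from an isomorphism of complexes which preserves contents. Hence, for $|\gamma|=n$,
\begin{equation}\label{eq:etw}
\dim H_{n-j}\big(B_n,(\C X)_{-\zeta}^{\otimes n}\big)_\gamma=\dim\Tor^{\fA}_{j,\gamma}.
\end{equation}
Both sides are invariant under Galois conjugation of $\zeta$, so duals can be ignored. Note that $\zeta$ and $-\zeta$ give the same $\nu$.

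\subsection{Graded algebras and extrapolation}
In this subsection, algebras are connected, and algebras and modules are $\N^k$-graded with finite-dimensional pieces. Let $m_j(A)$ be the least total degree in which $\Tor_j^A$ is nonzero, or $\infty$ if there is none.

\begin{lemma}\label{lem:super}
If $\Tor^A_j(M)_\gamma\ne0$, then $\gamma=\gamma'+\gamma''$ with $\Tor^A_{j,\gamma'}\ne0$ and $M_{\gamma''}\ne0$. The same holds for left modules. Consequently $m_{j+k}(A)\ge m_j(A)+m_k(A)$.
\end{lemma}
\begin{proof}
Filter $M$ by total degree. The graded pieces are sums of shifts of $\C$, which gives the first statement. Apply it to the $k$-th syzygy $M$ in a minimal resolution of $\C$. This module lies in degrees at least $m_k(A)$, and $\Tor^A_j(M)=\Tor^A_{j+k}$.
\end{proof}

This is the classical dimension shift. Vanishing in an $(N,I)$ staircase means $m_{N-I}\ge N+1$, so staircases $(N,I)$ and $(N',I')$ together give the staircase $(N+N'+1,I+I'+1)$. Iterating a single staircase recovers \cite[Theorem 1.2]{Ma26a}.

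\begin{lemma}\label{lem:rings}
Let $B\subset A$ be a graded subalgebra over which $A$ is a free left module. Suppose that $B^+A$ is the kernel of a surjection of graded algebras $A\to\Gamma$. Then $\Tor^A_j(\Gamma)=\Tor^B_j$. If $\Tor^A_{j,\gamma}\ne0$, then $(j,\gamma)=(j',\gamma')+(j'',\gamma'')$ with $\Tor^\Gamma_{j',\gamma'}\ne0$ and $\Tor^B_{j'',\gamma''}\ne0$.
\end{lemma}
\begin{proof}
The first claim holds because $\Gamma=\C\otimes_BA$. For the second, apply Lemma \ref{lem:super} to the spectral sequence $\Tor^\Gamma_{j'}(\C,\Tor^A_{j''}(\Gamma))\Rightarrow\Tor^A_{j'+j''}$.
\end{proof}

\subsection{Divided powers}
For a root of unity $\rho$, let $\Gamma_\rho$ have basis $x^{(a)}$ in degree $a\ge0$, with product $x^{(a)}x^{(b)}=\binom{a+b}a_\rho x^{(a+b)}$. Thus $\Gamma_1=\C[x]$. If $\rho$ has order $r\ge2$, the $q$-Lucas theorem gives $\Gamma_\rho=\C[x]/(x^r)\otimes\C[z]$ with $z=x^{(r)}$. The standard resolutions of the two factors then show that
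\begin{equation}\label{eq:gamma}
\Tor^{\Gamma_\rho}_{j,n}=0\ \text{ for } j>\frac{2n}r+1,\qquad\Tor^{\Gamma_\rho}_{2k,kr}\ne0\ \text{ for all }k.
\end{equation}

\section{Proof of main theorem}\label{sec:main}
\subsection{A simple example}
The Lyndon filtration degenerates $\fA$ to a braided tensor product of algebras $\Gamma_{\beta(\ell,\ell)}$, one for each Lyndon word $\ell$. Such filtrations go back to \cite{Rad79,Kha99}, and are a standard way to bound cohomology \cite{MPSW10}. Used directly, they give the wrong slope. Take $o=9$ and $X=\{0,1\}$. The word $\ell=001$ has $\beta(\ell,\ell)=-1$, so the degenerate algebra has $\Tor_{k,3k}\ne0$ for all $k$. This allows only slope $2/3$, whereas we want $7/9$.

In Hochschild homology, the contribution of $\ell$ depends on the total length $n'$ of the factors preceding it. We will see that a word can contribute only if $n'\equiv0,1\pmod9$, whereas a factor $001$ needs $n'\equiv2\pmod3$. So this factor never appears.

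\subsection{Twisted Hochschild homology}
Let $A$ be a graded algebra and $\sigma$ a character of its grading. Let $Z(A,\sigma)$ be the simplicial vector space with $Z_j=A^{\otimes(j+1)}$, in which $d_0,\dots,d_{j-1}$ multiply adjacent factors and
$$d_j(a_0\otimes\cdots\otimes a_j)=\sigma(a_j)\,a_ja_0\otimes a_1\otimes\cdots\otimes a_{j-1}.$$
Its homology is the twisted Hochschild homology $\HH_j(A,\sigma)$. The relation between these groups and $\Tor$ is due to Feng--Tsygan \cite{FT91} for Hopf algebras and to Hadfield--Kr\"ahmer \cite{HK} in the braided case. We prove the form we need.

\begin{proposition}\label{prop:split}
Fix a content $\gamma$, and let $\sigma$ be the character
$$\sigma(\alpha)=\beta(\gamma-\alpha,\alpha)\theta(\alpha)=\beta(\gamma,\alpha)\zeta^{-|\alpha|}(-1)^{\bar\alpha}.$$
Then $\Tor^{\fA}_{j,\gamma}$ is a direct summand of $\HH_j(\fA,\sigma)_\gamma$.
\end{proposition}
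\begin{proof}
Applying the counit $\varepsilon$ to $a_0$ maps $Z(\fA,\sigma)$ to the bar construction, whose $j$-th term is $\fA^{\otimes j}$. We construct a section in content $\gamma$. For $b=a_1\otimes\cdots\otimes a_j$, write the diagonal coaction as
$$\sum b'\otimes b''=\sum\prod_{i<k}\beta(a_i'',a_k')\ a_1'\cdots a_j'\otimes(a_1''\otimes\cdots\otimes a_j''),$$
and set $s(b)=\sum\sS(b')\otimes b''$. Then $(\varepsilon\otimes1)s=1$. The map $s$ commutes with $d_1,\dots,d_{j-1}$, because the coproduct is a map of braided algebras. By \eqref{eq:antipode},
$$s(b\otimes c)=\sum\beta(b,c')\,\sS(c')\sS(b')\otimes b''\otimes c''.$$
If $b\in\fA$, then $\sum\sS(b')b''=\varepsilon(b)$ gives $d_0s(b\otimes c)=\varepsilon(b)s(c)$.

Now let $c\in\fA$, with $b\otimes c$ of content $\gamma$. Then $\sigma(c'')=\beta(b,c'')\beta(c',c'')\theta(c'')$, so
$$d_js(b\otimes c)=\beta(b,c)\Big(\sum\beta(c',c'')\sS^2(c'')\sS(c')\Big)s(b).$$
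By \eqref{eq:antipode}, the bracket equals $\sS(\sum c'\sS(c''))=\varepsilon(c)$. Hence $s$ commutes with all the face maps.
\end{proof}

\subsection{Lyndon filtration}
A nonempty word is \emph{Lyndon} if it is lexicographically smaller than each of its nonempty proper suffixes. Every word factors uniquely as $w=\ell_1^{a_1}\cdots\ell_k^{a_k}$, with Lyndon words $\ell_1>\cdots>\ell_k$ and $a_i\ge1$. For this factorization, put
\begin{equation}\label{eq:ci}
l_i=|\ell_i|,\quad n_i=a_1l_1+\cdots+a_il_i,\quad\rho_i=\beta(\ell_i,\ell_i),\quad c_i=\zeta^{l_i(2n_{i-1}+l_i-1)}\rho_i^{a_i-1}.
\end{equation}
We identify a scalar $c$ with the character $a\mapsto c^a$ of the grading of $\Gamma_\rho$.

\begin{proposition}\label{prop:lyndon}
Summing over the words $w$ of content $\gamma$, we have
$$\dim\Tor^{\fA}_{j,\gamma}\le\sum_w\ \sum_{j_1+\cdots+j_k=j}\ \prod_{i=1}^k\dim\HH_{j_i}(\Gamma_{\rho_i},c_i)_{a_i}.$$
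\end{proposition}
\begin{proof}
Write two words as $u=\ell_1^{a_1}\cdots\ell_k^{a_k}$ and $v=\ell_1^{b_1}\cdots\ell_k^{b_k}$, allowing zero exponents, and put $u\odot v=\ell_1^{a_1+b_1}\cdots\ell_k^{a_k+b_k}$. By Radford's theorem \cite{Rad79}, \cite[Theorem 6.1]{Reu93}, every shuffle of all the Lyndon factors of $u$ and $v$ is at most $u\odot v$, and exactly $\prod(a_i+b_i)!$ shuffles give equality. These must be the shuffles which arrange the intact factors in non-increasing order. Therefore
\begin{equation}\label{eq:leading}
u*v=\prod_i\binom{a_i+b_i}{a_i}_{\rho_i}\prod_{i>i'}\beta(\ell_i,\ell_{i'})^{a_ib_{i'}}\cdot u\odot v+(\text{smaller words}).
\end{equation}

The operation $\odot$ is commutative and associative. As $u\odot v$ is the largest shuffle of $u$ and $v$, it is also strictly increasing in $u$ among words of a given length. So the value of $w_0\odot\cdots\odot w_j$ on a tensor of words defines a finite filtration of $Z(\fA,\sigma)_\gamma$ by subcomplexes. By \eqref{eq:leading}, the graded piece at $w=\ell_1^{a_1}\cdots\ell_k^{a_k}$ is the part of multidegree $(a_1,\dots,a_k)$ in
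$$Z(\Gamma_{\rho_1}\underline\otimes\cdots\underline\otimes\,\Gamma_{\rho_k},\sigma).$$
Here $x^{(a)}\in\Gamma_{\rho_i}$ has the content of $\ell_i^a$, and $\underline\otimes$ has product $(y_0\otimes z_0)(y_1\otimes z_1)=\beta(z_0,y_1)\,y_0y_1\otimes z_0z_1$.

Consider two factors $A,A'$, with total contents $\alpha,\alpha'$. The map
$$\bigotimes_i(y_i\otimes z_i)\longmapsto\prod_{i<i'}\beta(z_i,y_{i'})\ \Big(\bigotimes_iy_i\Big)\otimes\Big(\bigotimes_iz_i\Big)$$
is an isomorphism of simplicial vector spaces
$$Z(A\,\underline\otimes\,A',\sigma)_{\alpha,\alpha'}\cong Z\big(A,\sigma\beta(\alpha',\cdot)^{-1}\big)_\alpha\otimes Z\big(A',\sigma\beta(\cdot,\alpha)\big)_{\alpha'}.$$
This is clear for $d_0,\dots,d_{j-1}$. For $d_j$, moving the last factor to the front multiplies the displayed scalar by $\beta(z_j,\alpha)/\beta(\alpha',y_j)$, as required.

After iterating, the $i$-th factor is twisted by $\sigma(\ell_i)\beta(\ell_i,\gamma_-)/\beta(\gamma_+,\ell_i)$, where $\gamma_-$ and $\gamma_+$ are the contents of $w$ before and after $\ell_i^{a_i}$. For the character $\sigma$ of Proposition \ref{prop:split}, this equals $\beta(\ell_i,\gamma_-)^2\rho_i^{a_i-1}\theta(\ell_i)=c_i$. We conclude by the Eilenberg--Zilber theorem and Proposition \ref{prop:split}.
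\end{proof}

\begin{lemma}\label{lem:rankone}
Suppose that $a\ge1$ and $\HH_j(\Gamma_\rho,c)_a\ne0$. Then $c^a=1$ and $j\le a$. If $\rho=1$, then $j\le1$. If $\rho$ has order $r\ge2$, then $c^r=1$ and $j\le2a/r+1$. For every $c$, the series $\sum_{j,a}\dim\HH_j(\Gamma_\rho,c)_a\,u^jt^a$ is bounded coefficientwise, in these two cases respectively, by
$$\frac{1+ut}{1-t}\qquad\text{and}\qquad\frac{(1+ut)(1+ut^r)}{(1-t)(1-u^2t^r)}.$$
\end{lemma}
\begin{proof}
The normalized complex shows $j\le a$. For $\C[x]$, the homology is computed by the two-term complex with differential $(1-c)x$. In positive internal degree, this is exact unless $c=1$.

For $Q=\C[x]/(x^r)$, the periodic bimodule resolution gives the complex
$$\cdots\xrightarrow{(1-c)x}Q\xrightarrow{(1+c+\cdots+c^{r-1})x^{r-1}}Q\xrightarrow{(1-c)x}Q,$$
whose terms $2k$ and $2k+1$ are generated in degrees $kr$ and $kr+1$. If $c^r\ne1$, it is exact in positive internal degree. If $c^r=1\ne c$, its homology lies in degrees divisible by $r$. Now tensor with the complex for $\C[z]$, where $z$ has degree $r$ and twist $c^r$. All the claims follow, the two series being those of the complexes themselves.
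\end{proof}

\subsection{Finishing the proof}
Say that $w$ \emph{contributes} if its term in Proposition \ref{prop:lyndon} is nonzero for some $j$.

\begin{lemma}\label{lem:link}
Suppose that $w$ contributes. Then $o\mid n_i(n_i-1)$ for all $i$. If $\rho_i$ has order $r\ge2$, then $rl_i\ge\nu$.
\end{lemma}
\begin{proof}
Since $\rho_i=\pm\zeta^{l_i^2}$, Equation \eqref{eq:ci} gives $c_i^{a_i}=\zeta^{n_i(n_i-1)-n_{i-1}(n_{i-1}-1)}$. This equals $1$ by Lemma \ref{lem:rankone}, and $n_0=0$, so the first claim follows.

Put $l=l_i$ and $h=2n_{i-1}-1$. By the first claim, $h^2\equiv1\pmod o$. From $\rho_i^r=1$ we get $\zeta^{rl^2}=\iota$, where $\iota=(-1)^{r\bar\ell_i}$. From $c_i^r=1$ we then get $\zeta^{rlh}=\iota$. Raising to the odd power $h$ gives $\zeta^{rl}=\iota$. If $\iota=1$, we are done. If $\iota=-1$, then $r$ is odd, and $(\zeta^{rl})^l=-1$ forces $l$ to be odd. Hence $(-\zeta)^{rl}=1$.
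\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider a nonzero term in Proposition \ref{prop:lyndon}. Lemmas \ref{lem:rankone} and \ref{lem:link} give $j_i\le2a_il_i/\nu+1$ for every $i$. If $l_i\ge\nu/2$, then even $j_i\le a_i\le2a_il_i/\nu$. Let $C$ be the number of Lyndon words of length less than $\nu/2$. Summing over $i$ gives
\begin{equation}\label{eq:line}
\Tor^{\fA}_{j,n}=0\qquad\text{for }j>2n/\nu+C.
\end{equation}
Let $d=|X|$, $u=d^{\nu/2}$ and $t=e^{-\epsilon}/d$. The same two lemmas give
$$\sum_{j,n}\dim\Tor^{\fA}_{j,n}\,u^jt^n\le\prod_{\ell\text{ Lyndon}}\frac{(1+ut^{|\ell|})^2}{(1-t^{|\ell|})(1-u^2t^{\max(|\ell|,\nu)})}.$$
The product converges, since $u^2t^\nu<1$ and there are at most $d^l$ Lyndon words of length $l$. Thus
\begin{equation}\label{eq:betti}
\dim\Tor^{\fA}_{j,n}\ll_{d,o,\epsilon}e^{\epsilon n}d^{\,n-\nu j/2}.
\end{equation}
By \eqref{eq:etw}, this proves the vanishing line and the Betti number bound for $V=\C X$.

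Now let $V$ be any symmetric braided vector space, and put $k=6\dim V$. By the hook length formula, the irreducible representation of $S_{k^2}$ with square diagram has dimension at least $(k^2)!/(2k)^{k^2}\ge(k/2e)^{k^2}>\dim V^{\otimes k^2}$. By the branching rule, no diagram occurring in $V^{\otimes n}$ contains this square. By the hook theorem \cite{BR87}, all such diagrams occur in $(\C X)^{\otimes n}$ when $X$ has $k$ even and $k$ odd letters. The vanishing line for $\C X$ therefore implies the one for $V$.

Finally, let $X=\{0,1\}$. In contents involving only one letter, $\Tor^{\fA}$ is that of $\Gamma_\zeta$ or $\Gamma_{-\zeta}$. One of $\pm\zeta$ has order $\nu$, so $\Tor^{\fA}_{2k,k\nu}\ne0$ for all $k$ by \eqref{eq:gamma}.
\end{proof}

\section{Stronger vanishing for prime power orders}\label{sec:prime}
In this section $X=\{0,1\}$, contents are written $(a,b)$ with $n=a+b$, and the order of $\zeta$ is a prime power $\nu\ge3$. We show that classes near the vanishing line consist almost entirely of one letter. Put
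$$\vartheta=\frac2\nu-\frac4{2\nu+1}=\frac2{\nu(2\nu+1)}.$$

\begin{proposition}\label{prop:typeII}
Let $b^*=b$ if $\nu$ is odd, and $b^*=\min(a,b)$ if $\nu$ is even. Then $\Tor^{\fA}_{j,(a,b)}=0$ for $j>2n/\nu-\vartheta b^*+8$.
\end{proposition}

The plan is to analyze $\Tor_4$ by hand, and then extrapolate in a subalgebra from which the powers of single letters have been removed. This is similar in spirit to the extrapolation for cones of stabilization maps in \cite{Ma26b}.

\subsection{The fourth syzygies}
The intersections in the next proof are those in Berger's theory of $N$-Koszul algebras \cite{Ber01}.

\begin{lemma}\label{lem:four}
If $\Tor^{\fA}_{4,(a,b)}\ne0$ and $n\le2\nu$, then $n=2\nu$ and $\min(a,b)\le1$.
\end{lemma}
\begin{proof}
Let $E_j\otimes\fA$ be a minimal resolution of $\C$, so that $E_j=\Tor_j^{\fA}$. Since $\nu$ is a prime power, Lemma \ref{lem:link} shows that $E_j$ lies in degrees congruent to $0$ or $1$ modulo $\nu$. Put $U=\fA_1$. The map of braided Hopf algebras $T(U)\to\fA$ from the tensor algebra is therefore bijective in degrees below $\nu$. Hence its kernel $\cR$ in degree $\nu$ consists of primitive elements.

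Below degree $\nu$ we have $E_1=U$ and $E_2=0$, while $E_{2,\nu}=\cR$. For $1\le m<\nu$, the differential on $\cR\otimes U^{\otimes m}\subset E_2\otimes\fA$ multiplies together all tensor factors except the first. So below degree $2\nu$, the space $E_3$ is
$$J=(\cR\otimes U)\cap(U\otimes\cR),$$
placed in degree $\nu+1$. Exactness at $E_2\otimes\fA$ now gives
\begin{equation}\label{eq:overlap}
(\cR\otimes U^{\otimes m})\cap(U^{\otimes m}\otimes\cR)\subset J\otimes U^{\otimes(m-1)}\qquad(1\le m<\nu).
\end{equation}
The space $E_4$ vanishes in degrees at most $\nu+1$, and hence below $2\nu$. Put $\cR_i=U^{\otimes i}\otimes\cR\otimes U^{\otimes(\nu-i)}$. Then
$$E_{4,2\nu}=\ker\big(J\otimes U^{\otimes(\nu-1)}\to\cR\otimes\fA_\nu\big)=\cR_0\cap\cR_1\cap\cR_\nu.$$
By \eqref{eq:overlap}, $\cR_i\cap\cR_\nu\subset\cR_{i+1}$ for $1\le i<\nu$. Hence $E_{4,2\nu}=\bigcap_{i=0}^\nu\cR_i$.

Write an element of $J$ as $\sum_xx\,r_x=\sum_xr'_x\,x$, where $x$ runs over the letters and $r_x,r'_x\in\cR$. Take the $(\nu,1)$ component of the coproduct of $T(U)$. Primitivity gives
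$$\sum_x\beta(x,r_x)\,r_x\otimes x=\sum_xr'_x\otimes x.$$
Thus the cyclic rotation of the $\nu+1$ factors, taken with Koszul signs, acts on $J$ by the scalar $\zeta^{-\nu}=1$.

It follows that any $v\in E_{4,2\nu}$ is fixed by the cycles $s_i=(i,i+1,\dots,i+\nu)$ for $1\le i\le\nu$. The element $s_i^{-1}s_{i+1}$ is a $3$-cycle on $\{i,i+\nu,i+\nu+1\}$. Conjugating it by powers of $s_i$ gives $3$-cycles on $\{k,k+1,i+\nu+1\}$ for $i\le k<i+\nu$. The supports of all these $3$-cycles form a connected cover of $\{1,\dots,2\nu\}$, so $v$ is fixed by the alternating group. If a word has two $0$s and two $1$s, then swapping both pairs is an even permutation which multiplies it by $-1$. Such a word cannot occur in $v$.
\end{proof}

\subsection{Three subalgebras}
Let $\Gamma^i\subset\fA$ be spanned by the powers of the letter $i$, so that $\Gamma^0=\Gamma_\zeta$ and $\Gamma^1=\Gamma_{-\zeta}$. Let $K_0$ be spanned by the words not beginning with $0$, let $K_1$ be spanned by the words not ending with $1$, and put $K=K_0\cap K_1$. These are subalgebras.

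If $w$ does not begin with $0$, then $w*0^a$ is a nonzero multiple of $0^aw$ plus words with fewer initial $0$s. If $w$ does not end with $1$, then $w*1^b$ is $w1^b$ plus words with fewer final $1$s. So multiplication gives bijections
\begin{equation}\label{eq:factor}
K_0\otimes\Gamma^0\cong\fA,\qquad K_1\otimes\Gamma^1\cong\fA,\qquad K\otimes\Gamma^1\cong K_0,\qquad K\otimes\Gamma^0\cong K_1.
\end{equation}
In each bijection $B\otimes\Gamma^i\cong A$, every nonempty word of $B$ contains the letter other than $i$. Hence $B^+A$ is the kernel of the projection $A\to\Gamma^i$, and Lemma \ref{lem:rings} applies in all four cases.

\begin{lemma}\label{lem:K}
We have $\Tor^K_{j,n}=0$ for $j>(2/\nu-\vartheta)n+3$.
\end{lemma}
\begin{proof}
Suppose that $\Tor^K_{4,(a,b)}\ne0$ with $n\le2\nu$. By \eqref{eq:factor}, $\fA$ is free over $K$, so $\Tor^K_4=\Tor_4^{\fA}(\C\otimes_K\fA)$. Lemmas \ref{lem:super} and \ref{lem:four} then give $\min(a,b)\le1$. But every nonempty word of $K$ contains both letters, so the bar complex shows that $a,b\ge4$. This contradiction proves $m_4(K)\ge2\nu+1$. By Lemma \ref{lem:super}, $m_j(K)\ge\lfloor j/4\rfloor(2\nu+1)$, which gives the claim.
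\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:typeII}]
Suppose first that $\nu$ is odd. Then $-\zeta$ has order $2\nu$, and $1/\nu\le2/\nu-\vartheta$. By Lemma \ref{lem:rings}, Lemma \ref{lem:K} and \eqref{eq:gamma}, we get $\Tor^{K_0}_{j,n}=0$ for $j>(2/\nu-\vartheta)n+4$. Applying Lemma \ref{lem:rings} to $K_0\subset\fA$ then gives vanishing for $j>2n/\nu-\vartheta b+5$.

Now let $\nu$ be even, so that both $\pm\zeta$ have order $\nu$. For $\gamma=(a,b)$, put $\phi_0(\gamma)=2n/\nu-\vartheta a$ and $\phi_1(\gamma)=2n/\nu-\vartheta b$. Both are increasing in $a$ and $b$. The same three results give
$$\Tor^{\fA}_j(\Gamma^i)_\gamma=\Tor^{K_i}_{j,\gamma}=0\qquad\text{for }j>\phi_i(\gamma)+4.$$
Let $Q_i=\Gamma^i/(z)=\C[x]/(x^\nu)$, regarded as an $\fA$-module. As $z$ is not a zero divisor in $\Gamma^i$, we get $\Tor_j^{\fA}(Q_i)_\gamma=0$ for $j>\phi_i(\gamma)+5$.

The exact sequence $0\to\C\to Q_i\xrightarrow{x}Q_i\to\C\to0$ defines a class $y_i\in\Ext^2_{\fA}(\C,\C)$. Its content is $(\nu,0)$ for $i=0$ and $(0,\nu)$ for $i=1$. It acts on $\Tor^{\fA}_{j,\gamma}$ as the composite of two connecting maps, and both are injective if $j>\phi_i(\gamma)+6$. Hence $y_1y_0$ acts injectively if $j>\max(\phi_0(\gamma),\phi_1(\gamma))+8$. But $y_1y_0$ lies in the dual of $\Tor^{\fA}_{4,(\nu,\nu)}$, which is zero by Lemma \ref{lem:four}. So $\Tor^{\fA}_{j,\gamma}=0$ in this range.
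\end{proof}

\section{Gauss sums over multiples of a fixed polynomial}\label{sec:typeI}
Here $\chi$ has any order $o\ge3$. The letters $f,g,d$ denote monic polynomials, and $|f|=q^{\deg f}$. For $h\ne0$, put
$$G(h,f)=\sum_{r\bmod f}\Big(\frac rf\Big)e\Big(\frac{hr}f\Big),\qquad C_h(n)=\sum_{\deg f=n}G(h,f),\qquad\Psi_h(u)=\sum_nC_h(n)u^n.$$

\subsection{Kubota's series}
The rationality of $\Psi_h$ is due to Hoffstein \cite{Hof92} and Patterson \cite{Pat07}. We give a direct proof of an explicit form.

\begin{lemma}\label{lem:kubota}
Let $L=\deg h+1$. For $n>L$,
$$C_h(n)=(1-q^{-1})\,q^{\,n+\lceil(n-L)/o\rceil}\sum_{\substack{0\le m\le L\\ m\equiv n\ (o)}}q^{-m}C_h(m).$$
\end{lemma}
\begin{proof}
Reduced fractions $r/f$ with $\deg r<\deg f=n$ correspond to continued fractions $[0;A_1,\dots,A_k]$ with $\deg A_i\ge1$ and $\sum\deg A_i=n$. Let $\alpha_i$ be the leading coefficient of $A_i$, and put $D_i=\deg(A_1\cdots A_i)$ and $n_i=n-D_i$. The $i$-th remainder in Euclid's algorithm has degree $n_i$ and leading coefficient $(\alpha_1\cdots\alpha_i)^{-1}$. Applying reciprocity for the resultant at each step gives
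$$\Res(f,r)=\prod_{i=1}^k(-1)^{n_{i-1}n_i}\alpha_i^{-n_{i-1}-n_i}.$$

Let $i$ be maximal with $D_i\le L$, and let $x=[0;A_1,\dots,A_i]$. Then $|r/f-x|=q^{-D_i-D_{i+1}}\le q^{-L-1}$, so $e(hr/f)=e(hx)$. The sum over $\alpha_{i+1},\dots,\alpha_k$ therefore vanishes unless $o$ divides each of $n_i,\dots,n_k$. In that case $r/f$ and $x$ have the same residue symbol.

It remains to count these tails, given $m=D_i\equiv n\pmod o$. There are $\kappa=\lceil(n-L)/o\rceil$ integers in $(L,n]$ congruent to $n$, and $\{D_{i+1},\dots,D_k\}$ is any subset of them containing $n$. Each subset gives $(q-1)^{k-i}q^{n-m}$ tails. The total is $(q-1)q^{\kappa-1}q^{n-m}$.
\end{proof}

Since $C_1(0)=1$ and $C_1(1)=q\tau(\chi)$, we obtain
\begin{equation}\label{eq:C1}
C_1(n)=(1-q^{-1})q^{n/2}M_\chi(n)\quad(n\ge2),\qquad\Psi_1(u)=\frac{(1+q\tau(\chi)u)(1-q^ou^o)}{1-q^{o+1}u^o}.
\end{equation}

The lemma also shows that for $n>L$, the quantity $q^{-n-n/o}C_h(n)$ depends only on $h$ and $i=n\bmod o$. Call it $\Theta(h,i)$. Up to a nonzero constant, it is the residue at $s=1+1/o$ of $\sum_{\deg f\equiv i}G(h,f)|f|^{-s}$. These residues are the Fourier coefficients of the $o$-fold metaplectic theta function, and we use one known fact about them.

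\begin{theorem}[Periodicity Theorem \cite{KP84}; see \cite{Hof92,Pat07} for $\F_q(t)$]\label{thm:period}
For every monic $d$, we have $\Theta(hd^o,i)=\Theta(h,i)$.
\end{theorem}

\subsection{The Type I estimate}
\begin{proposition}\label{prop:typeI}
For squarefree $g$ of degree $b$ and all $n\ge0$,
$$\sum_{\deg f=n,\ g\mid f}G_\chi(f)=C_1(n)\prod_{\pi\mid g}\frac1{|\pi|+1}+O_q\big(q^{\,n+(o+2)b}\big).$$
\end{proposition}
\begin{proof}
We use the standard local evaluations. For coprime $f_1,f_2$ we have $G(h,f_1f_2)=(\frac{f_1}{f_2})(\frac{f_2}{f_1})G(h,f_1)G(h,f_2)$. Let $d$ be squarefree and $k\ge1$. If $\pi\nmid d$, then $G(d^o,\pi^k)=G_\chi(\pi^k)$, which vanishes for $k\ge2$. If $\pi\mid d$, then $G(d^o,\pi^k)$ is $|\pi|^o(1-|\pi|^{-1})$ for $k=o$, is $|\pi|^oG_\chi(\pi)$ for $k=o+1$, and vanishes otherwise.

Put $z_\pi=(qu)^{o\deg\pi}$ and $v_\pi=1+(1-|\pi|^{-1})z_\pi$. Removing $o$-th powers from the modulus gives
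$$\Psi_{d^o}(u)=\sum_fG_\chi(f)u^{\deg f}\prod_{\pi\mid d,\ \pi\mid f}z_\pi\prod_{\pi\mid d,\ \pi\nmid f}v_\pi.$$
Let $W(u)=\sum_{g\mid f}G_\chi(f)u^{\deg f}$. Since $v_\pi-z_\pi=1-z_\pi/|\pi|$, inclusion--exclusion yields
$$W(u)\prod_{\pi\mid g}\Big(1-\frac{z_\pi}{|\pi|}\Big)=\sum_{d\mid g}\mu(d)\Psi_{d^o}(u)\prod_{\pi\mid g/d}v_\pi.$$
By Lemma \ref{lem:kubota} and Theorem \ref{thm:period}, $P_d=\Psi_{d^o}-\Psi_1$ is a polynomial of degree at most $ob+1$. Substituting,
$$W=\Psi_1\prod_{\pi\mid g}\frac{(1-|\pi|^{-1})z_\pi}{1-z_\pi/|\pi|}+\frac{\sum_{d\mid g}\mu(d)P_d\prod_{\pi\mid g/d}v_\pi}{\prod_{\pi\mid g}(1-z_\pi/|\pi|)}.$$
The poles of $\Psi_1$ are simple. At each of them $z_\pi=|\pi|^{-1}$, so the first product equals $\prod_{\pi\mid g}(|\pi|+1)^{-1}$. Hence $W-\Psi_1\prod_{\pi\mid g}(|\pi|+1)^{-1}$ is holomorphic on $|u|\le1/q$.

On the circle $|u|=1/q$ we have $|\Psi_1|\le3$, $|z_\pi|=1$, $|v_\pi|\le2$ and $|1-z_\pi/|\pi||\ge2/3$. The trivial bound $|C_h(m)|\le q^{2m}$ gives $|P_d|\le4q^{ob+1}$ there. So our function is $O(q^{ob+1}(9/2)^b)$ on this circle, and Cauchy's estimate finishes the proof.
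\end{proof}

\section{Proof of arithmetic statements}\label{sec:arith}
\subsection{Reduction to homology}
For $f$ of degree $n$, the Hasse--Davenport relation and Pellet's formula give
$$G_\chi(f)=\mu(f)(-\tau(\chi))^n\chi\big((-1)^{\binom n2}\disc f\big),\qquad\mu(f)=(-1)^n\xi(\disc f);$$
see \cite[Section 2]{Saw24}. It follows that $\mu(f)G_\chi(f)=\lambda_nG_{\chi\xi}(f)$. For $a+b=n$, define
$$T_\chi(a,b)=\sum_{\deg f=a}\ \sum_{\deg g=b}\mu(g)G_\chi(fg).$$
For squarefree $F$ of degree $n\ge1$, the sum $-\sum_{g\mid F}\mu(g)\deg g$ is $n$ if $F$ is prime and $0$ otherwise. Therefore
\begin{equation}\label{eq:sieve}
nq^{n/2}S_\chi(n)=-\sum_{a+b=n}b\,T_\chi(a,b),\qquad T_\chi(a,b)=\lambda_nT_{\chi\xi}(b,a),\qquad S_\chi(n)=-\lambda_nS_{\chi\xi}(n).
\end{equation}

\begin{lemma}\label{lem:trace}
Let $X=\{0,1\}$ and let $\zeta$ have order $o$. Then
$$|T_\chi(a,b)|\le q^n\sum_jq^{j/2}\dim\Tor^{\fA}_{j,(a,b)}.$$
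\end{lemma}
\begin{proof}
We argue as in \cite[Section 8]{Ma26a}. Up to a factor of absolute value $q^{n/2}$, $T_\chi(a,b)$ is the sum of $\xi(\disc f)\chi(\disc fg)$ over the $\F_q$-points of the two-colored configuration space $\Conf^{a,b}$. This is the trace function of a product $\mathcal L$ of Kummer sheaves. The sheaf $\mathcal L$ lifts to characteristic zero, and its Betti numbers are unchanged by the lift. This is the comparison theorem for complements of relative normal crossings divisors \cite[Proposition 7.7]{EVW16}; see also \cite[Theorem 4.1.1]{ES26}.

Over $\C$, up to Galois conjugation of $\zeta$, half-twists of two roots of $f$ and of two roots of $g$ act by $-\zeta$ and $\zeta$ respectively. A full twist of roots of different colors acts by $\zeta^2$. The induction of this character to $B_n$ is the summand of content $(a,b)$ in $(\C_\wedge)_{-\zeta}^{\otimes n}$. By Shapiro's lemma, Poincar\'e duality and \eqref{eq:etw},
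$$\dim H_c^{n+j}\big(\Conf^{a,b}_{\bar\F_q},\mathcal L\big)=\dim\Tor^{\fA}_{j,(a,b)}.$$
The Frobenius eigenvalues on this group have absolute value at most $q^{(n+j)/2}$ \cite{Del80}. The Grothendieck--Lefschetz trace formula gives the claim.
\end{proof}

\subsection{Bias in Gauss sums}
\begin{proof}[Proof of Theorem \ref{thm:general}]
By \eqref{eq:sieve}, Lemma \ref{lem:trace}, \eqref{eq:line} and \eqref{eq:betti},
$$|S_\chi(n)|\ll_{o,\epsilon}q^{n/2}e^{\epsilon n}2^n\sum_{0\le j\le2n/\nu+C}(q/2^\nu)^{j/2}.$$
There are $O(n)$ terms, and each is at most $q^{C/2}\max(1,q^{1/\nu}/2)^n$. The theorem follows after adjusting $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:patterson}]
Replacing $\chi$ by $\chi\xi$ inverts $\lambda_n$, so by \eqref{eq:sieve} the statements for $\chi$ and $\chi\xi$ are equivalent. We may therefore assume $o=\nu$. Put $\eta=1/(2\nu(\nu+3))$. Call a quantity \emph{negligible} if it is $O_q(q^{(1+1/\nu-\delta)n})$ for some $\delta=\delta(q,\nu)>0$. We split the first sum in \eqref{eq:sieve} according to the quantity $b^*$ of Proposition \ref{prop:typeII}.

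\emph{The range $b^*>\eta n$.} By Proposition \ref{prop:typeII}, only degrees $j\le2n/\nu-\vartheta\eta n+8$ occur. Since $q>2^\nu$, Lemma \ref{lem:trace} and \eqref{eq:betti} give
$$|T_\chi(a,b)|\ll_{q,\epsilon}q^{\,n+n/\nu}\,e^{\epsilon n}\,(q/2^\nu)^{-\vartheta\eta n/2}.$$
For small enough $\epsilon$, the total over this range is negligible.

\emph{The range $b\le\eta n$.} Summing Proposition \ref{prop:typeI} against $\mu(g)$ gives
$$T_\chi(a,b)=\kappa_bC_1(n)+O_q\big(q^{\,n+n/(2\nu)}\big),$$
where
$$\kappa(v)=\sum_b\kappa_bv^b=\prod_\pi\Big(1-\frac{v^{\deg\pi}}{|\pi|+1}\Big)=(1-v)\prod_\pi\Big(1+\frac{v^{\deg\pi}}{(|\pi|+1)(|\pi|-v^{\deg\pi})}\Big).$$
The last product is holomorphic for $|v|<q$. At $v=1$ it equals $\prod_\pi(1-|\pi|^{-2})^{-1}=(1-q^{-1})^{-1}$. Thus
$$\kappa_b\ll_qq^{-b/2},\qquad\kappa(1)=0,\qquad\kappa'(1)=-(1-q^{-1})^{-1}.$$
Up to a negligible error, this range contributes $-\kappa'(1)C_1(n)$, which is $q^{n/2}M_\chi(n)$ by \eqref{eq:C1}.

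If $\nu$ is odd, these two ranges cover all $(a,b)$. Also $q^{n/2}M_{\chi\xi}(n)$ is negligible, because $\chi\xi$ has order $2\nu$. This proves the theorem for odd $\nu$.

\emph{The range $a\le\eta n$, for even $\nu$.} Now $\chi\xi$ also has order $\nu$. By \eqref{eq:sieve} and the preceding estimate applied to $\chi\xi$, this range contributes, up to a negligible error,
$$-\lambda_n(1-q^{-1})q^{n/2}M_{\chi\xi}(n)\sum_{a\ge0}(n-a)\kappa_a=-\lambda_nq^{n/2}M_{\chi\xi}(n).$$
Adding the three ranges and dividing by $nq^{n/2}$ completes the proof.
\end{proof}

\begin{thebibliography}{MPSW10}
\bibitem[BR87]{BR87} A. Berele and A. Regev, \emph{Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras}, Adv. Math. 64 (1987).
\bibitem[Ber01]{Ber01} R. Berger, \emph{Koszulity for nonquadratic algebras}, J. Algebra 239 (2001).
\bibitem[DDHL]{DDHL} C. David, A. Dunn, A. Hamieh and H. Lin, \emph{Quartic Gauss sums over primes and metaplectic theta functions}, arXiv:2306.11875.
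\bibitem[DFL25]{DFL25} C. David, A. Florea and M. Lal\'in, \emph{Nonvanishing of $L$-functions associated to fixed order characters over function fields}, arXiv:2506.07815.
\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[DR24]{DR24} A. Dunn and M. Radziwi\l\l, \emph{Bias in cubic Gauss sums: Patterson's conjecture}, Ann. of Math. 200 (2024).
\bibitem[ES26]{ES26} J. Ellenberg and M. Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, arXiv:2601.01242.
\bibitem[ETW17]{ETW17} J. Ellenberg, T. Tran and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.
\bibitem[EVW16]{EVW16} J. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).
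\bibitem[FT91]{FT91} P. Feng and B. Tsygan, \emph{Hochschild and cyclic homology of quantum groups}, Comm. Math. Phys. 140 (1991).
\bibitem[HK]{HK} T. Hadfield and U. Kr\"ahmer, \emph{Braided homology of quantum groups}, arXiv:math/0701193.
\bibitem[HBP79]{HBP79} D. R. Heath-Brown and S. J. Patterson, \emph{The distribution of Kummer sums at prime arguments}, J. Reine Angew. Math. 310 (1979).
\bibitem[Hof92]{Hof92} J. Hoffstein, \emph{Theta functions on the $n$-fold metaplectic cover of $\mathrm{SL}(2)$---the function field case}, Invent. Math. 107 (1992).
\bibitem[KP84]{KP84} D. Kazhdan and S. J. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984).
\bibitem[Kha99]{Kha99} V. Kharchenko, \emph{A quantum analog of the Poincar\'e--Birkhoff--Witt theorem}, Algebra and Logic 38 (1999).
\bibitem[Ma26a]{Ma26a} Z. Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\F_q[t]$}, arXiv:2606.26440.
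\bibitem[Ma26b]{Ma26b} Z. Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\F_q[t]$}, arXiv:2611.23721.
\bibitem[MPSW10]{MPSW10} M. Mastnak, J. Pevtsova, P. Schauenburg and S. Witherspoon, \emph{Cohomology of finite-dimensional pointed Hopf algebras}, Proc. London Math. Soc. 100 (2010).
\bibitem[OAI26]{OAI26} OpenAI, \emph{An unconditional first moment for cubic Gauss sums}, preprint (2026), github.com/openai/math.
\bibitem[Pat78]{Pat78} S. J. Patterson, \emph{On the distribution of Kummer sums}, J. Reine Angew. Math. 303/304 (1978).
\bibitem[Pat07]{Pat07} S. J. Patterson, \emph{Note on a paper of J. Hoffstein}, Glasgow Math. J. 49 (2007).
\bibitem[Rad79]{Rad79} D. Radford, \emph{A natural ring basis for the shuffle algebra and an application to group schemes}, J. Algebra 58 (1979).
\bibitem[Reu93]{Reu93} C. Reutenauer, \emph{Free Lie algebras}, Oxford University Press, 1993.
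\bibitem[Ros98]{Ros98} M. Rosso, \emph{Quantum groups and quantum shuffles}, Invent. Math. 133 (1998).
\bibitem[Saw24]{Saw24} W. Sawin, \emph{General multiple Dirichlet series from perverse sheaves}, J. Number Theory 262 (2024).
\end{thebibliography}
\end{document}
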